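\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ass}{Assumption}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}^{3}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\arsinh}{\operatorname{arsinh}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\eps}{\varepsilon}

\title{Finitely generated non-sharp discontinuous groups\\ for the group manifold $\mathrm{PSL}(2,\mathbb{C})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gu\'eritaud and Kassel characterized the proper actions on the group manifold $\mathrm{PO}(n,1)$ given by a pair of representations $(j,\rho)$ with $j$ geometrically finite: $\rho$ must be uniformly contracted relative to $j$. They asked whether finite generation is enough for this criterion. We show that it is not, in every dimension $n\geq3$. Each closed orientable surface group of genus at least two has a properly discontinuous action on $\mathrm{PSL}(2,\mathbb{C})$ which is not sharp, with $j$ purely loxodromic and $\rho$ of dense image. The maximal number of points of an orbit in a pseudo-ball can moreover be made to grow faster than any given function of the radius. The construction adapts Kannaka's infinitely generated examples for $\mathrm{AdS}^{3}$, with Margulis tubes in place of free generators.
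\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The properness criterion of Gu\'eritaud--Kassel}

Let $G$ be a simple Lie group of real rank one. Fix a point $o$ in its Riemannian symmetric space and put $\|g\|:=\dist(o,go)$. The group $G\times G$ acts on the \emph{group manifold} $G$ by $(\alpha,\beta)x=\alpha x\beta^{-1}$. A discrete subgroup $\Gamma\subset G\times G$ is a \emph{discontinuous group} for $G$ if it acts properly discontinuously and freely. Following Kassel--Kobayashi \cite{KK}, it is called \emph{sharp} if there are $\kappa>0$ and $C\geq0$ with
\[
\bigl|\|\alpha\|-\|\beta\|\bigr|\geq \kappa(\|\alpha\|+\|\beta\|)-C\qquad\text{for all }(\alpha,\beta)\in\Gamma .
\]
By Kassel \cite{Ka08}, a torsion-free discontinuous group has, up to exchanging the factors, the form
\[
\Gamma^{j,\rho}:=\{(j(\gamma),\rho(\gamma))\mid\gamma\in\Gamma_{0}\},
\]
where $j,\rho\colon\Gamma_{0}\to G$ are homomorphisms, $j$ is injective with discrete image, and $\|\rho(\gamma)\|\leq\|j(\gamma)\|$ for all but finitely many $\gamma$. Such a pair is called \emph{left admissible}.

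Let $C(j,\rho)\in[0,\infty]$ be the infimum of the Lipschitz constants of the $(j,\rho)$-equivariant self-maps of the symmetric space.

\begin{fact}[Gu\'eritaud--Kassel {\cite[Thm.~1.8]{GK}}]\label{fact:GK}
Let $G=\mathrm{PO}(n,1)$ and let $j$ be geometrically finite. Then $(j,\rho)$ is left admissible if and only if $C(j,\rho)<1$. In that case $\Gamma^{j,\rho}$ is sharp.
\end{fact}

For $n=2$ this covers all finitely generated groups (see also \cite{Ka09}), and it fails for infinitely generated ones \cite[Sect.~10.1]{GK}. For $n\geq3$ a finitely generated Kleinian group may be geometrically infinite. Among the open questions in \cite[App.~C]{GK} is whether Fact~\ref{fact:GK} holds for such groups, in particular for $n=3$. We answer this in the negative. Write $\ell(g)$ for the translation length of $g$.

\begin{thm}\label{thm:main}
Let $G=\mathrm{PSL}(2,\mathbb{C})$, and let $\Gamma_{0}$ be the fundamental group of a closed orientable surface of genus at least two. There is a left admissible pair $j,\rho\colon\Gamma_{0}\to G$ with the following properties.
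\begin{enumerate}[label=$(\arabic*)$]
\item $j(\Gamma_{0})$ has no parabolic element, and $\rho(\Gamma_{0})$ is dense in $G$.
\item The discontinuous group $\Gamma^{j,\rho}$ is not sharp, and $C(j,\rho)\geq1$.
\item $\ell(\rho(\gamma))<\ell(j(\gamma))$ for every $\gamma\neq1$, but $\sup_{\gamma\neq1}\ell(\rho(\gamma))/\ell(j(\gamma))=1$.
\end{enumerate}
\end{thm}

Thus neither the Lipschitz form nor the translation length form of the criterion survives, and the failure is not due to cusps or to a degenerate $\rho$.

\subsection{The counting and other groups of rank one}

Let $B(R):=\{x\in G\mid\|x\|\leq R\}$ be the pseudo-ball of radius $R$, and set
\[
N_{\Gamma}(x,R):=\#(\Gamma x\cap B(R)),\qquad N_{\Gamma}(R):=\sup_{x\in G}N_{\Gamma}(x,R).
\]
For sharp $\Gamma$, the function $N_{\Gamma}(R)$ grows at most exponentially \cite[Lem.~4.6]{KK}. Kannaka \cite{Kan} showed that no bound at all holds for infinitely generated discontinuous groups for $\mathrm{AdS}^{3}=\mathrm{SL}(2,\mathbb{R})$. Finite generation does not restore a bound:

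\begin{thm}\label{thm:count}
Given an increasing function $f\colon\mathbb{R}\to\mathbb{R}_{>0}$, the pair in Theorem~\ref{thm:main} can be chosen so that $\Gamma=\Gamma^{j,\rho}$ satisfies
\[
\lim_{R\to\infty}\frac{N_{\Gamma}(R)}{f(R)}=\infty .
\]
\end{thm}

\begin{cor}\label{cor:rankone}
Let $G'$ be a connected simple Lie group of real rank one with finite center, not locally isomorphic to $\mathrm{SL}(2,\mathbb{R})$ or $\mathrm{SU}(2,1)$. For every increasing $f$ there is a non-sharp discontinuous group $\Gamma$ for the group manifold $G'$ which is a closed surface group and satisfies $N_{\Gamma}(R)/f(R)\to\infty$. In particular, Fact~\ref{fact:GK} extends to all finitely generated $\Gamma_{0}$ only for $n=2$.
\end{cor}

Table~\ref{table} compares these statements with earlier results.

\begin{table}[htb]
\centering
\caption{Sharpness and counting for group manifolds of rank one}\label{table}
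\begin{tabular}{|c|c|c|c|c|}
\hline
 & $G$ & $\Gamma$ & sharp & $N_{\Gamma}(R)$\\ \hline
\cite{Ka09,GK} & $\mathrm{SL}(2,\mathbb{R})$ & finitely generated & always & $e^{O(R)}$\\ \hline
\cite{GK} & $\mathrm{PO}(n,1)$ & $j$ geom.\ finite & always & $e^{O(R)}$\\ \hline
\cite{KT} & any & cocompact & always & $e^{O(R)}$\\ \hline
\cite{GK,Kan} & $\mathrm{SL}(2,\mathbb{R})$ & infinitely generated & not always & no bound\\ \hline
this paper & $\mathrm{PSL}(2,\mathbb{C})$ & surface group & not always & no bound\\ \hline
\end{tabular}
\end{table}

\begin{rem}
The rank one hypothesis is what makes the question nontrivial. For the group manifold $\mathrm{SL}(2,\mathbb{R})^{2}$, the cyclic group generated by $((g,u),(g,1))$, with $g$ hyperbolic and $u$ parabolic, is already discontinuous and not sharp. We leave open the case of $\mathrm{SU}(2,1)$. Also, the orbit which realizes the count in Theorem~\ref{thm:count} depends on $R$. We make no claim about the growth of a single orbit, which \cite{Kan} controls in its setting.
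\end{rem}

Our starting point is the method of \cite{Kan}, which builds on \cite[Sect.~10.1]{GK}. There the difference $\|j(\gamma)\|-\|\rho(\gamma)\|$ is estimated by a sum of positive contributions, one for each letter of $\gamma$. Infinitely many letters can be given enormous size while contributing little, and sequences of free parameters decide how little.

We prove an estimate of the same kind (Proposition~\ref{prop:key}) in which the letters are the passages of a geodesic through Margulis tubes. A finitely generated Kleinian group can have infinitely many tubes. We arrange that $\rho$ is parabolic on the cores of infinitely many of them, where $j$ is almost parabolic. A long passage through such a tube then displaces $o$ by almost the same amount under $j$ and under $\rho$.

The three-dimensional ingredients are known. Surface groups with arbitrarily short geodesics go back to Thurston \cite{Th} and Bonahon--Otal \cite{BO}. Gluing blocks along a path of pants decompositions is as in Agol \cite{Ag}. The distinction between the height and the twisting of a tube comes from Minsky's model \cite{Mi}.

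\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects elementary estimates and the two results on hyperbolic $3$-manifolds that we use. Section~\ref{sec:constr} associates a pair $(j,\rho)$ with two sequences of integers and proves that it is left admissible. In Section~\ref{sec:count} we choose the sequences and prove Theorems~\ref{thm:main} and~\ref{thm:count}. Corollary~\ref{cor:rankone} is deduced in Section~\ref{sec:appl}.

\medskip
\noindent\textbf{Notation.} Until Section~\ref{sec:appl}, $G=\mathrm{PSL}(2,\mathbb{C})$ and $o\in\HH$ is the point fixed by $\mathrm{PSU}(2)$. For a hyperbolic manifold $M$, the set $M^{<\eps}$ consists of the points lying on an essential loop of length less than $\eps$, and $M^{\geq\eps}$ is its complement.

\section{Preliminary results about $\mathrm{PSL}(2,\mathbb{C})$}\label{sec:prelim}

\subsection{Displacements and tubes}

We have $2\cosh\|g\|=\sum|g_{ik}|^{2}$. The triangle inequality gives
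\begin{equation}\label{eq:triangle}
\bigl|\|\alpha\|-\|\beta\|\bigr|\leq\|x\|+\|\alpha x\beta^{-1}\|\qquad(\alpha,\beta,x\in G).
\end{equation}
Hence $\Gamma\subset G\times G$ acts properly discontinuously on $G$ if, for each $R$, only finitely many $(\alpha,\beta)\in\Gamma$ satisfy $|\|\alpha\|-\|\beta\||\leq R$. This is the easy half of the criterion of Benoist \cite{Be} and Kobayashi \cite{Ko}.

\begin{lem}\label{lem:tube}
Let $r>0$, and let $\mathcal{L}$ be a geodesic line in $\HH$.
\begin{enumerate}[label=$(\arabic*)$]
\item Two points at distance $r$ from $\mathcal{L}$ and at distance $\tau$ from each other can be joined, on the boundary of the $r$-neighborhood of $\mathcal{L}$, by a path of length $w$ with
\[
w\leq\pi\sinh(\tau/2)\quad\text{and}\quad w\leq(\tau+\pi)\cosh r .
\]
\item If $g$ is loxodromic with axis $\mathcal{L}$ and $\dist(p,\mathcal{L})\geq r$, then
\[
|\tr^{2}g-4|\leq 4\sinh^{2}(\dist(p,gp)/2)\big/\sinh^{2}r .
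\]
\end{enumerate}
\end{lem}

\begin{proof}
In cylindrical coordinates about $\mathcal{L}$, let two points of radius $r$ differ by the height $z\geq0$ and the angle $\theta\in[0,\pi]$. Their distance $\tau$ satisfies
\begin{equation}\label{eq:cyl}
\sinh^{2}(\tau/2)=\cosh^{2}r\,\sinh^{2}(z/2)+\sinh^{2}r\,\sin^{2}(\theta/2).
\end{equation}
The helix joining them has length $w=(z^{2}\cosh^{2}r+\theta^{2}\sinh^{2}r)^{1/2}$. Now (1) follows from $\sinh(z/2)\geq z/\pi$, $\sin(\theta/2)\geq\theta/\pi$ and $z\leq\tau$. If $g$ has complex length $z\pm\sqrt{-1}\,\theta$, then $|\tr^{2}g-4|=4\sinh^{2}(z/2)+4\sin^{2}(\theta/2)$. So (2) also follows from \eqref{eq:cyl}.
\end{proof}

\subsection{Maximal cusps and Dehn filling}

The first fact is a case of Thurston's hyperbolization theorem for pared manifolds. The manifold in it is the convex core of a maximally cusped Kleinian group.

\begin{fact}[see \cite{Mo,KMS}]\label{fact:block}
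Let $F$ be a closed orientable surface of genus two or a four-punctured sphere. Let $P_{0},P_{1}$ be pants decompositions of $F$ with no curve in common. Then
\[
F\times[0,1]\smallsetminus(P_{0}\times\{0\}\cup P_{1}\times\{1\})
\]
has a complete hyperbolic metric of finite volume whose boundary consists of totally geodesic thrice-punctured spheres. Its ends are rank one cusps, with cross-sections flat annuli bounded by horocycles of the boundary.
\end{fact}

The \emph{normalized length} of a slope on a torus cusp is its length on a cross-section divided by the square root of the area of that cross-section.

\begin{fact}[Futer--Purcell--Schleimer \cite{FPS}]\label{fact:fill}
For every $0<\eps\leq1/2$ there is $L_{0}>0$ with the following property. Let $Y$ be an orientable complete hyperbolic $3$-manifold of finite volume. On each cusp $e$ choose a slope $\sigma_{e}$, of normalized length $L_{e}$, and suppose that $\sum_{e}L_{e}^{-2}\leq L_{0}^{-2}$. Then the Dehn filling $M$ along these slopes is hyperbolic, and the cores $\Sigma_{e}$ are geodesics. Moreover, $Y$ can be identified with $M\smallsetminus\bigcup_{e}\Sigma_{e}$, with $\sigma_{e}$ the meridian of $\Sigma_{e}$, so that
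\[
Y^{\geq2\eps}\subset M^{\geq\eps}\subset Y^{\geq\eps/2},
\]
and at each point of $M^{\geq\eps}$ the two Riemannian norms differ by a factor of at most $2$.
\end{fact}

This is the qualitative content of \cite[Thm.~1.2]{FPS} in its filling form \cite[Sect.~9]{FPS}, used with the thresholds $\eps$ and $2\eps$. It refines work of Hodgson--Kerckhoff \cite{HK} and Brock--Bromberg \cite{BB}. What matters to us is that $L_{0}$ depends neither on $Y$ nor on the number of cusps.

\section{The discontinuous groups $\Gamma(\lambda,k)$}\label{sec:constr}

In this section $S$ is a closed orientable surface of genus two, with a fixed hyperbolic metric, and $\Gamma_{0}=\pi_{1}(S)$. Simple closed curves are taken geodesic. The construction depends on two sequences of positive integers:
\begin{itemize}
\item the \emph{heights} $\lambda=(\lambda_{n})_{n\in\Z}$;
\item the \emph{twists} $k=(k_{n})_{n\in\Z}$.
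\end{itemize}
The letter $C$, with or without a subscript, denotes positive constants that are independent of $\lambda$, $k$ and of the parameters $t$, $m$ introduced below.

\subsection{Construction of $\rho$}

Write $\Gamma_{0}=\langle a,c,b,d\mid[a,c][b,d]\rangle$ with standard generators, and use the same letters for the corresponding simple closed curves. For $0<t<1$ define $\rho\colon\Gamma_{0}\to G$ by
\[
\rho(a)=\rho(b)=1,\qquad
\rho(c)=\pm\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
\rho(d)=\pm\begin{pmatrix}1&0\\ \sqrt{-1}\,t&1\end{pmatrix}.
\]
The value of $t$ will be fixed in Proposition~\ref{prop:key}. If $|\gamma|$ denotes the word length, then
\begin{equation}\label{eq:rho}
\|\rho(\gamma)\|\leq t|\gamma|,\qquad\|\rho(c)^{n}\|=2\arsinh(t|n|/2).
\end{equation}

\begin{lem}\label{lem:rho}
The image of $\rho$ is dense in $G$. There are pants decompositions
\[
P=\{b,c,s\},\qquad P'=\{b,c,s'\},\qquad Q=\{a,a',a''\},
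\]
independent of $t$, such that $s\neq s'$, $P$ and $Q$ have no curve in common, and $\rho$ is trivial on each of these curves except $c$.
\end{lem}

\begin{proof}
The image is non-elementary. It is not discrete, by J\o rgensen's inequality and $t<1$. So its closure either is $G$ or preserves a circle. The second case is excluded because $\tr^{2}\rho(cd)=(2+\sqrt{-1}\,t^{2})^{2}$ is not real.

The surface $F:=S\smallsetminus(b\cup c)$ is a four-punctured sphere. Choose distinct curves $s,s'$ in $F$ that separate $S$. The group $\pi_{1}(F)$ is freely generated by two conjugates of $b^{\pm1}$ and one conjugate of $c$. Since $s$ and $s'$ are null-homologous in $S$, they have exponent sum zero in the last generator. Thus $\rho$ kills them.

Next, $\rho$ kills every loop in the four-punctured sphere $S\smallsetminus(a\cup b)$. Choose there a simple closed curve $a'$ of homology class $[a]\pm[b]$. Then $S\smallsetminus(a\cup a')$ is again a four-punctured sphere whose loops are killed by $\rho$. Let $a''$ be any non-peripheral essential simple closed curve in it other than $b$ and $s$.
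\end{proof}

\subsection{Construction of $j$}

Fact~\ref{fact:block} provides two hyperbolic \emph{blocks}
\begin{align*}
W&=S\times[0,1]\smallsetminus(Q\times\{0\}\cup P\times\{1\}),\\
U&=F\times[0,1]\smallsetminus(s\times\{0\}\cup s'\times\{1\}).
\end{align*}
The complete finite-area hyperbolic structure of a thrice-punctured sphere is unique up to isotopy. We may therefore assume that $W$ and $U$ induce the same metric on $S\smallsetminus P=F\smallsetminus s$.

The \emph{$n$-th chamber} is the sequence of pants decompositions
\[
Q,\ P,\ P',\ P,\ P',\ \ldots,\ P',\ P,\ Q
\]
in which $P'$ occurs $\lambda_{n}$ times. For $m\geq1$, arrange the chambers $n=-m,\ldots,m$ in cyclic order, identifying the last term of each with the first term of the next. This gives a cyclic sequence $(P_{i})_{i\in\Z/\nu\Z}$ for some $\nu$. For every curve $\beta$ and every maximal run of consecutive indices $i,\ldots,i'$ whose decompositions contain $\beta$, remove $\beta\times[i,i']$ from $S\times\mathbb{R}/\nu\Z$. Call the complement $Y_{m}$, and let $\pr\colon Y_{m}\to S$ be the projection.

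The part of $Y_{m}$ between two consecutive integer levels is $W$, $U$ or a mirror image of one of them. So a chamber consists of $2\lambda_{n}$ copies of $U$ between two copies of $W$. The blocks are glued by isometries along totally geodesic surfaces. For small $\eta>0$, take in each cusp of a block the cross-section whose boundary horocycles have length $\eta$. These annuli fit together into flat tori. Hence $Y_{m}$ is a complete hyperbolic manifold of finite volume, with one cusp $e$ for each run.

We attach the following notation to a cusp $e$.
\begin{itemize}
\item $\beta_{e}$ is its curve, and $n(e)\in[-m,m]$ is its chamber. A cusp at a level $Q$ is assigned to the chamber which begins there.
\item $H_{e}$ is the closed cusp neighborhood bounded by the torus just described.
\item $l_{e}$ is the slope of the horocycles of length $\eta$, and $\mu_{e}$ is the meridian of the removed set in $S\times\mathbb{R}/\nu\Z$. These slopes meet once.
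\end{itemize}
Chamber $n$ has exactly one cusp with $\beta_{e}=c$, which we call $e_{n}$. Let $S_{0}$ be the middle level surface of the first $W$-block of chamber $0$, and fix a base point $p_{0}\in S_{0}$. We identify $\pi_{1}(S_{0},p_{0})$ with $\Gamma_{0}$ through $\pr$.

\begin{lem}\label{lem:uniform}
There are $\eta>0$ and $0<\eps\leq1/2$, with $2\eps$ less than the Margulis constant, such that the following hold for all $\lambda$ and $m$.
\begin{enumerate}[label=$(\arabic*)$]
\item The $H_{e}$ are embedded, pairwise disjoint, and disjoint from $S_{0}$. The set $\pr(H_{e})$ lies in a fixed closed annulus around $\beta_{e}$.
\item The complement of the interiors of the $H_{e}$ lies in $Y_{m}^{\geq2\eps}$. The smaller neighborhood $H'_{e}\subset H_{e}$, on whose boundary $l_{e}$ has length $\eps/4$, lies in $Y_{m}^{<\eps/2}$.
\item The map $\pr$ increases the length of paths in $Y_{m}^{\geq\eps/2}$ by a factor of at most $C$.
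\item There is a $C$-Lipschitz map $\psi\colon Y_{m}\to\mathbb{R}/(2m+1)\Z$ that is constant on each $H_{e}$ and sends chamber $n$ into $[n,n+1]$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\eta$ so small that (1) holds in each of the two blocks and that the cusp neighborhoods of $W$ miss $S\times\{1/2\}$. Removing the cusp neighborhoods from a block leaves a compact set. A neighborhood of uniform size of this set in $Y_{m}$ has only finitely many possible isometry types, since there are finitely many blocks and gluings. This gives the first part of (2) for small $\eps$, and the second part is clear. By (2), $Y_{m}^{\geq\eps/2}$ is covered by copies of two fixed compact subsets of $W$ and $U$, which gives (3).

For (4), choose a smooth function $\psi_{W}\colon W\to[0,1/2]$. Make it equal to $0$ on the boundary and the cusp neighborhoods belonging to $Q$, and equal to $1/2$ on those belonging to $P$. On chamber $n$, let $\psi$ be $n+\psi_{W}$ on the first block, $n+1/2$ on the $U$-blocks, and $n+1-\psi_{W}$ on the last block.
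\end{proof}

Fix $\eta$ and $\eps$, and let $L_{0}$ be given by Fact~\ref{fact:fill}. Define the filling slopes by
\[
\sigma_{e}:=\begin{cases}\mu_{e}&\text{if }\beta_{e}=c,\\ \mu_{e}+k_{n(e)}l_{e}&\text{otherwise.}\end{cases}
\]
Let $\Lambda_{e}$ be the length of $\sigma_{e}$ on $\partial H_{e}$, and let $L_{e}$ be its normalized length. For the cusps of chamber $n$, these numbers depend on $\lambda_{n}$ and $k_{n}$ but not on $m$.

\begin{ass}\label{ass}
For every $n\in\Z$, we have $\sum_{e\,:\,n(e)=n}L_{e}^{-2}\leq2^{-|n|-2}L_{0}^{-2}$.
\end{ass}

The torus $\partial H_{e_{n}}$ is a cycle of flat annuli of circumference $\eta$, and $4\lambda_{n}$ of them come from $U$-blocks. Let $h\geq C^{-1}\lambda_{n}$ be the sum of their widths. The torus has area $\eta h$, and $\mu_{e_{n}}$ crosses every annulus. Therefore
\begin{equation}\label{eq:tall}
\Lambda_{e_{n}}\geq h\geq C^{-1}\lambda_{n},\qquad L_{e_{n}}^{2}\geq h/\eta\geq C^{-1}\lambda_{n}.
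\end{equation}
For the other cusps of the chamber, $L_{e}\to\infty$ as $k_{n}\to\infty$. So there are thresholds $\lambda_{n}^{0}\geq|n|+1$ such that Assumption~\ref{ass} holds whenever each $\lambda_{n}\geq\lambda_{n}^{0}$ and each $k_{n}$ is large in terms of $n$ and $\lambda_{n}$.

From now on we impose Assumption~\ref{ass}. Fact~\ref{fact:fill} then gives closed hyperbolic manifolds $M_{m}\supset Y_{m}$.

\begin{lem}\label{lem:filled}
The manifolds $M_{m}$ have the following properties.
\begin{enumerate}[label=$(\arabic*)$]
\item $M_{m}$ fibers over the circle with fiber $S_{0}$, so $\Gamma_{0}\subset\pi_{1}(M_{m},p_{0})$. The homomorphism $\rho\circ\pr_{*}$ on $\pi_{1}(Y_{m},p_{0})$ descends to $\pi_{1}(M_{m},p_{0})$, and its restriction to $\Gamma_{0}$ is $\rho$.
\item The components of $M_{m}^{<\eps}$ are tubes $T_{e}\subset H_{e}\cup\Sigma_{e}$ with cores $\Sigma_{e}$, one for each cusp. Their radii $r_{e}$ satisfy
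\[
C^{-1}\Lambda_{e}\leq\sinh r_{e}\leq C\Lambda_{e}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Each removed set shrinks vertically to a curve in a level surface, and $l_{e}$ is the framing given by that surface. Filling along $\mu_{e}+kl_{e}$ amounts to cutting along the level and regluing by a power of a Dehn twist. So the fibration persists. The map $\pr_{*}$ kills every $\mu_{e}$. By Lemma~\ref{lem:rho}, $\rho\circ\pr_{*}$ kills $l_{e}$ when $\beta_{e}\neq c$. Hence it kills every $\sigma_{e}$.

(2) By Fact~\ref{fact:fill} and Lemma~\ref{lem:uniform}(2), the set $M_{m}^{<\eps}$ contains all the $\Sigma_{e}$ and is contained in the disjoint union of the solid tori $H_{e}\cup\Sigma_{e}$. By the Margulis lemma, each component is a tube around a closed geodesic. If it lies in $H_{e}\cup\Sigma_{e}$, that geodesic is homotopic to a power of $\Sigma_{e}$, so it is $\Sigma_{e}$.

The slope $\sigma_{e}$ has a representative on $\partial H_{e}\subset M_{m}^{\geq\eps}$ whose length in $M_{m}$ is at most $2\Lambda_{e}$. It lifts to a closed curve in $\HH$ that winds once around a lift of $T_{e}$ without entering it. Thus $2\pi\sinh r_{e}\leq2\Lambda_{e}$.

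Conversely, a meridian circle of $\partial T_{e}$ has length at most $4\pi\sinh r_{e}$ in $Y_{m}$. It is homotopic in $Y_{m}$ to $\sigma_{e}$, and it avoids $H'_{e}$. Lift it to $\HH$ and project it to the horosphere covering $\partial H'_{e}$ that is preserved by its holonomy. This does not increase length, so $4\pi\sinh r_{e}\geq\eps\Lambda_{e}/(4\eta)$.
\end{proof}

\begin{rem}
The cusps $e_{n}$ are filled without twisting, and their slopes are long only because the tori are tall. Twisting $k$ times would force $\rho$ to take the value $\rho(c)^{-k}$ on the curve $\mu_{e_{n}}$, whose length does not depend on $k$. This would ruin the estimate of the next subsection.
\end{rem}

Let $j_{m}\colon\Gamma_{0}\to G$ be the restriction of the holonomy of $M_{m}$, normalized so that $o$ lies over $p_{0}$. Then $\|j_{m}(\gamma)\|$ is the length of the geodesic loop at $p_{0}$ representing $\gamma$. The generators of $\Gamma_{0}$ are represented by fixed loops in $S_{0}\subset M_{m}^{\geq\eps}$, so their images under $j_{m}$ are bounded. We pass to a subsequence along which $j_{m}$ converges to a homomorphism $j$, and we set
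\[
\Gamma(\lambda,k):=\Gamma^{j,\rho}.
\]
Since $p_{0}\in M_{m}^{\geq\eps}$, we have
\begin{equation}\label{eq:discrete}
\|j(\gamma)\|\geq\eps\qquad\text{for all }\gamma\neq1 .
\end{equation}
In particular, $j$ is injective with discrete image.

\subsection{A key proposition}

For $r,\tau\geq0$ put
\[
\phi_{r}(\tau):=\max\Bigl\{0,\ \tau-2\arsinh\frac{(\tau+\pi)\cosh r}{\pi}\Bigr\}.
\]
This function is non-increasing in $r$. For fixed $r$, it tends to infinity with $\tau$.

\begin{prop}\label{prop:key}
There is $t\in(0,1)$, independent of $\lambda$, $k$ and $m$, with the following property. Let $\gamma\in\Gamma_{0}\smallsetminus\{1\}$. Suppose that its geodesic loop in $M_{m}$ spends the time $\tau_{0}$ in $M_{m}^{\geq\eps}$, and passes through the tubes $T_{e(1)},\ldots,T_{e(q)}$ for the times $\tau_{1},\ldots,\tau_{q}$. Then:
\begin{enumerate}[label=$(\arabic*)$]
\item $q\leq C\tau_{0}$, and $|n(e(i))|\leq C\tau_{0}$ for all $i$;
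\item $\displaystyle\|j_{m}(\gamma)\|-\|\rho(\gamma)\|\geq\frac{\tau_{0}}{2}+\sum_{i=1}^{q}\phi_{r_{e(i)}}(\tau_{i})$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The loop must leave a fixed embedded ball around $p_{0}$ that misses all the $H_{e}$. Hence $\tau_{0}\geq C^{-1}$, and additive constants can be absorbed into $C\tau_{0}$.

Two distinct lifts of tubes to $\HH$ are at distance at least $\eps$. Otherwise some point would be moved less than $2\eps$ by two elements with different axes, contrary to the Margulis lemma. The lifted tubes are convex, so a geodesic meets each of them in at most one interval. It follows that $q\leq1+\tau_{0}/\eps\leq C\tau_{0}$.

Extend $\psi$ continuously to $M_{m}$. It is constant on each tube and $C$-Lipschitz on $M_{m}$, so it varies by at most $C\tau_{0}$ along the loop. The distance between $[0,1]$ and $[n,n+1]$ in $\mathbb{R}/(2m+1)\Z$ is at least $|n|-1$ when $|n|\leq m$. This gives the bound on $n(e(i))$.

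(2) Replace the $i$-th passage by the homotopic path on $\partial T_{e(i)}$ provided by Lemma~\ref{lem:tube}(1), and let $w_{i}$ be its length. The new loop $\omega$ lies in $M_{m}^{\geq\eps}\subset Y_{m}^{\geq\eps/2}$. By Lemma~\ref{lem:filled}(1), we have $\rho(\gamma)=\rho(\pr_{*}\omega)$. By Fact~\ref{fact:fill} and Lemma~\ref{lem:uniform}(3), $\pr$ multiplies the $M_{m}$-length of each piece of $\omega$ by at most $C$.

For each of the seven curves $\beta$ of Lemma~\ref{lem:rho}, fix a path from $\pr(p_{0})$ to the annulus around $\beta$. This makes $\beta$ an element of $\Gamma_{0}$. For $\beta=c$, choose the path so that this element is the generator $c$.

The $i$-th replaced piece lies in $H_{e(i)}$, so its projection lies in the annulus around $\beta_{e(i)}$. Join both of its endpoints to $\pr(p_{0})$ by a path of bounded length in the annulus, followed by the fixed path. We obtain a factorization
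\[
\pr_{*}\omega=g_{0}\,\beta_{e(1)}^{\,u_{1}}\,g_{1}\cdots\beta_{e(q)}^{\,u_{q}}\,g_{q}
\]
with
\[
\sum_{i=0}^{q}|g_{i}|\leq C(\tau_{0}+q+1)\leq C\tau_{0},\qquad|u_{i}|\leq C_{1}(w_{i}+1).
\]

Each $\rho(\beta_{e(i)})$ is either trivial or equal to $\rho(c)$. Suppose that $tC_{1}\leq2/\pi$. Since $\arsinh$ is $1$-Lipschitz, \eqref{eq:rho} gives
\[
\|\rho(\beta_{e(i)})^{u_{i}}\|\leq2\arsinh\frac{tC_{1}(w_{i}+1)}{2}\leq2\arsinh\frac{w_{i}}{\pi}+tC_{1}.
\]
Adding up the factors and using $q\leq C\tau_{0}$, we get
\[
\|\rho(\gamma)\|\leq C_{2}t\tau_{0}+\sum_{i=1}^{q}2\arsinh\frac{w_{i}}{\pi}.
\]
Fix $t\in(0,1)$ with $tC_{1}\leq2/\pi$ and $tC_{2}\leq1/2$. As $\|j_{m}(\gamma)\|=\tau_{0}+\tau_{1}+\dots+\tau_{q}$, we obtain
\[
\|j_{m}(\gamma)\|-\|\rho(\gamma)\|\geq\frac{\tau_{0}}{2}+\sum_{i=1}^{q}\Bigl(\tau_{i}-2\arsinh\frac{w_{i}}{\pi}\Bigr).
\]
The two bounds on $w_{i}$ in Lemma~\ref{lem:tube}(1) say that the $i$-th summand is at least $\phi_{r_{e(i)}}(\tau_{i})$.
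\end{proof}

We keep this value of $t$ for the rest of the paper.

\subsection{Proper discontinuity of the action}

\begin{prop}\label{prop:proper}
Under Assumption~\ref{ass}, the following hold.
\begin{enumerate}[label=$(\arabic*)$]
\item $\|\rho(\gamma)\|\leq\|j(\gamma)\|$ for all $\gamma$, and for every $R$ only finitely many $\gamma$ satisfy $\|j(\gamma)\|-\|\rho(\gamma)\|<R$. Hence $\Gamma(\lambda,k)$ is a discontinuous group for $G$, and $(j,\rho)$ is left admissible.
\item $j(\Gamma_{0})$ has no parabolic element.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:filled}(2), the tubes $T_{e}$ with $|n(e)|\leq A$ have radius at most some $r(A)$, independent of $m$.

(1) The first inequality follows from Proposition~\ref{prop:key}(2) in the limit. Suppose that $\gamma\neq1$ and $\|j(\gamma)\|-\|\rho(\gamma)\|<R$. The same inequality holds for $j_{m}$ when $m$ is large. Proposition~\ref{prop:key} gives
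\[
\tau_{0}\leq2R,\qquad q\leq2CR,\qquad\phi_{r(2CR)}(\tau_{i})\leq R\quad(1\leq i\leq q).
\]
So each $\tau_{i}$, and hence $\|j_{m}(\gamma)\|$, is bounded by a number independent of $m$ and $\gamma$. The same bound holds for $\|j(\gamma)\|$. As $j$ is injective with discrete image, there are finitely many such $\gamma$. The action is properly discontinuous by \eqref{eq:triangle}, and it is free because $\Gamma_{0}$ is torsion-free.

(2) Suppose that $j(\gamma)$ is parabolic, and choose $p\in\HH$ with $\dist(p,j(\gamma)p)<\eps$. For large $m$, the point $p$ lies in a lift of some tube $T_{e}$ whose axis is that of $j_{m}(\gamma)$. Since $\psi$ is Lipschitz, $|n(e)|\leq C\dist(o,p)+1$. So $r_{e}$ is bounded, and the axes of the $j_{m}(\gamma)$ meet a fixed compact set. A limit of these axes is a geodesic preserved by $j(\gamma)$, which is impossible for a parabolic element.
\end{proof}

\section{Construction of $\Gamma$ with large counting}\label{sec:count}

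\subsection{Almost parabolic elements}

Let $n\neq0$. Consider the $W$-block of chamber $n$ that faces chamber $0$. Choose a path from $p_{0}$ to a point of $\partial H_{e_{n}}$ in the interior of this block. Let it run only through this block and the blocks between it and $p_{0}$, and let it avoid the interiors of all the $H_{e}$. Follow the path, go once around the horocycle $l_{e_{n}}$, and return.

For $m\geq|n|$ this loop lies in a product region of $M_{m}$ bounded on one side by $S_{0}$, and the region does not depend on $m$. So the loop defines an element $\gamma_{n}\in\Gamma_{0}$ independent of $m$. Let $D_{n}$ be its length in $Y_{m}$, and put $v_{n}:=\rho(\gamma_{n})$.

\begin{lem}\label{lem:gamma}
The number $D_{n}$ and the element $v_{n}$ depend only on the heights $\lambda_{i}$ with $0\leq i<n$ if $n>0$, and with $n<i\leq0$ if $n<0$. The element $v_{n}$ is parabolic, and
\[
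\eps\leq\|j(\gamma_{n})\|\leq2D_{n},\qquad|\tr^{2}j(\gamma_{n})-4|\leq C_{3}\lambda_{n}^{-2}.
\]
\end{lem}

\begin{proof}
The loop is chosen in a union of blocks determined by the listed heights. By Lemma~\ref{lem:filled}(1), $v_{n}$ is the image under $\rho$ of the projection of the loop to $S$. This projection is conjugate to $c^{\pm1}$, and the first two assertions follow.

The loop lies in $M_{m}^{\geq\eps}$, so $\|j_{m}(\gamma_{n})\|\leq2D_{n}$. The lower bound is \eqref{eq:discrete}. The horocycle $l_{e_{n}}$ is homotopic to $\Sigma_{e_{n}}$, lies outside $T_{e_{n}}$, and has length at most $2\eta$ in $M_{m}$. Thus $j_{m}(\gamma_{n})$ moves by at most $2\eta$ some point at distance at least $r_{e_{n}}$ from its axis. By Lemma~\ref{lem:filled}(2) and \eqref{eq:tall}, we have $\sinh r_{e_{n}}\geq C^{-1}\lambda_{n}$. Apply Lemma~\ref{lem:tube}(2) and let $m\to\infty$.
\end{proof}

\begin{lem}\label{lem:compact}
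Let $v\in G$ be parabolic, and let $K\subset G\smallsetminus\{1\}$ be compact. There is $R(K,v)>0$ with the following property. For every integer $J\geq1$ there is $\delta>0$ such that, if $g\in K$ and $|\tr^{2}g-4|\leq\delta$, then some $x\in G$ satisfies
\[
\|g^{u}xv^{-u}\|\leq R(K,v)\qquad\text{for }u=0,1,\ldots,J .
\]
\end{lem}

\begin{proof}
The set $K_{0}:=\{g\in K\mid\tr^{2}g=4\}$ is compact and consists of parabolic elements. The map $x\mapsto xvx^{-1}$ from $G$ onto the set of parabolic elements is open. Hence there is $R_{0}$ such that every element of $K_{0}$ equals $xvx^{-1}$ with $\|x\|\leq R_{0}$. Put $R(K,v):=R_{0}+1$.

If no $\delta$ worked for a given $J$, a sequence of counterexamples $g_{i}$ would converge to some $xvx^{-1}\in K_{0}$ with $\|x\|\leq R_{0}$. But then $g_{i}^{u}xv^{-u}\to x$ for each $u\leq J$, a contradiction.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:count}}

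We treat genus two first. The heights are chosen alternately on the two sides of chamber $0$. In this way, the radius belonging to the next tube is known before the current height is fixed.

\medskip
\noindent\emph{Choice of the sequences.}
Put $\lambda_{0}:=\lambda_{0}^{0}$, and enumerate the nonzero integers as $n_{1},n_{2},\ldots=1,-1,2,-2,\ldots$. Set
\begin{gather*}
K_{i}:=\{g\in G\mid\eps\leq\|g\|\leq2D_{n_{i}}\},\\
R_{i}:=\max\{i,\,R(K_{1},v_{n_{1}}),\ldots,R(K_{i},v_{n_{i}})\}.
\end{gather*}
By Lemma~\ref{lem:gamma}, $K_{i}$ and $v_{n_{i}}$ depend only on $\lambda_{0}$ and $\lambda_{n_{i-2}},\lambda_{n_{i-4}},\ldots$.

Suppose that $\lambda_{n_{1}},\ldots,\lambda_{n_{i-1}}$ have been chosen. Then both $R_{i}$ and $R_{i+1}$ are determined. Choose an integer $J_{i}$ with
\begin{equation}\label{eq:J}
J_{i}\geq i\,f(R_{i+1})\qquad\text{and}\qquad\|v_{n_{i}}^{J_{i}}\|\geq iR_{i}.
\end{equation}
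Let $\delta_{i}$ be given by Lemma~\ref{lem:compact} for $K_{i}$, $v_{n_{i}}$ and $J_{i}$. Choose $\lambda_{n_{i}}\geq\lambda_{n_{i}}^{0}$ with $C_{3}\lambda_{n_{i}}^{-2}\leq\delta_{i}$. Once all heights are fixed, choose the twists so that Assumption~\ref{ass} holds.

Let $\Gamma:=\Gamma(\lambda,k)$. By Proposition~\ref{prop:proper} and Lemma~\ref{lem:rho}, the pair $(j,\rho)$ is left admissible and satisfies Theorem~\ref{thm:main}(1). By Lemmas~\ref{lem:gamma} and~\ref{lem:compact}, there are $x_{i}\in G$ with
\begin{equation}\label{eq:orbit}
j(\gamma_{n_{i}})^{u}\,x_{i}\,\rho(\gamma_{n_{i}})^{-u}\in B(R_{i})\qquad(0\leq u\leq J_{i}).
\end{equation}

\medskip
\noindent\emph{The counting.}
The action is free and $\gamma_{n_{i}}$ has infinite order, so the points in \eqref{eq:orbit} are distinct. For $R_{i}\leq R\leq R_{i+1}$, \eqref{eq:J} gives
\[
N_{\Gamma}(R)\geq N_{\Gamma}(x_{i},R_{i})\geq J_{i}\geq i\,f(R).
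\]
Since $R_{i}\to\infty$, this proves Theorem~\ref{thm:count}.

\medskip
\noindent\emph{Non-sharpness.}
Put $\zeta_{i}:=\gamma_{n_{i}}^{J_{i}}$. By \eqref{eq:triangle} and \eqref{eq:orbit}, we have $0\leq\|j(\zeta_{i})\|-\|\rho(\zeta_{i})\|\leq2R_{i}$. By \eqref{eq:J}, we have $\|\rho(\zeta_{i})\|\geq iR_{i}$. Therefore
\begin{equation}\label{eq:ratio}
\|j(\zeta_{i})\|\to\infty\qquad\text{and}\qquad\|\rho(\zeta_{i})\|/\|j(\zeta_{i})\|\to1 .
\end{equation}
So $\Gamma$ is not sharp. If $\Phi\colon\HH\to\HH$ is $(j,\rho)$-equivariant and $L$-Lipschitz, then $\|\rho(\gamma)\|\leq L\|j(\gamma)\|+2\dist(o,\Phi(o))$ for all $\gamma$. By \eqref{eq:ratio}, $L\geq1$. This proves Theorem~\ref{thm:main}(2).

\medskip
\noindent\emph{Translation lengths.}
Let $\gamma\neq1$. Applying Proposition~\ref{prop:proper}(1) to the powers of $\gamma$ gives $\ell(\rho(\gamma))\leq\ell(j(\gamma))$. If equality held, both elements would be loxodromic, and $\|j(\gamma^{u})\|-\|\rho(\gamma^{u})\|$ would be bounded in $u$. This contradicts the same proposition.

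Since $\rho$ has dense image, there is a finite set $E\subset\Gamma_{0}$ such that matrices representing $\rho(E)$ span $\mathrm{M}(2,\mathbb{C})$. The operator norm of a matrix representing $g\in G$ is $e^{\|g\|/2}$. Hence there is $\kappa>0$ with
\[
\max_{\xi\in E}|\tr(g\rho(\xi))|\geq\kappa e^{\|g\|/2}\qquad(g\in G).
\]
We also have $|\tr g|\leq2e^{\ell(g)/2}$. So we can choose $\xi_{i}\in E$ with
\[
\ell(\rho(\zeta_{i}\xi_{i}))\geq\|\rho(\zeta_{i})\|-O(1),\qquad\ell(j(\zeta_{i}\xi_{i}))\leq\|j(\zeta_{i})\|+O(1).
\]
Together with \eqref{eq:ratio}, this proves Theorem~\ref{thm:main}(3).

\medskip
\noindent\emph{Higher genus.}
The group of any closed orientable surface of genus at least two is a subgroup $\Gamma_{1}$ of finite index in $\Gamma_{0}$. Restrict $j$ and $\rho$ to it. The conclusions of Proposition~\ref{prop:proper} persist, and $\rho(\Gamma_{1})$ is dense because $G$ is connected. Multiplying each $\zeta_{i}$ by one of finitely many coset representatives gives a sequence in $\Gamma_{1}$ satisfying \eqref{eq:ratio}. So (2) and (3) follow as above. Each $\Gamma_{0}$-orbit is a union of $[\Gamma_{0}:\Gamma_{1}]$ orbits of $\Gamma_{1}$, so $N_{\Gamma}(R)$ decreases by at most that factor. \qed

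\section{Application to other groups of rank one}\label{sec:appl}

\begin{proof}[Proof of Corollary~\ref{cor:rankone}]
The Lie algebra of $G'$ is $\mathfrak{so}(n,1)$ or $\mathfrak{su}(n,1)$ with $n\geq3$, or $\mathfrak{sp}(n,1)$ with $n\geq2$, or $\mathfrak{f}_{4(-20)}$. Each of these contains $\mathfrak{so}(3,1)$. For the last two families, use $\mathfrak{sp}(1,1)\cong\mathfrak{so}(4,1)$ and $\mathfrak{so}(8,1)\subset\mathfrak{f}_{4(-20)}$.

We obtain a homomorphism $\iota\colon\mathrm{SL}(2,\mathbb{C})\to G'$ with kernel in $\{\pm1\}$. Its image has an orbit in the symmetric space of $G'$ that is totally geodesic and homothetic to $\HH$. With a suitable base point on this orbit, $\|\iota(g)\|=\kappa\|g\|$ for some $\kappa>0$. A change of base point alters $\|\cdot\|$ by a bounded amount and does not affect the statement.

Take $(j,\rho)$ as constructed above for the function $R\mapsto f(\kappa R)$. The representation $j$ lifts to $\mathrm{SL}(2,\mathbb{C})$ because it is injective with discrete torsion-free image \cite{Cu}. The representation $\rho$ lifts by its definition. Compose the lifts with $\iota$. All displacements are multiplied by $\kappa$, so Proposition~\ref{prop:proper}(1) and \eqref{eq:ratio} show that the resulting group is a discontinuous group for $G'$ and is not sharp. Lifting the points $x_{i}$ in \eqref{eq:orbit} and applying $\iota$ gives the counting.

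For $G'=\mathrm{SO}_{0}(n,1)$ with $n\geq3$, the pair is left admissible, and \eqref{eq:ratio} again excludes equivariant maps with Lipschitz constant less than $1$. This proves the last assertion.
\end{proof}

\end{document}
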